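\documentclass{elsart}
\usepackage{amsmath, amssymb}

\renewcommand{\phi}{\varphi}
\newcommand{\BB}{\mathbb}
\newcommand{\g}{\mathfrak}
\newcommand{\X}{\mathcal X}
\newcommand{\Or}{\mathcal O}
\newcommand{\V}{\mathcal V}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\EP}{\operatorname{EP}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\pv}{\operatorname{p.v.}}
\newcommand{\separate}{\vskip11pt}

\newtheorem{ex}[thm]{Example}

\begin{document}

\begin{frontmatter}

\title{\bf A fixed point formula for the Euler--Poincar\'e multiplicities
of real spherical pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\tableofcontents

\begin{abstract}
Let $G_{\BB R}$ be a real reductive group and $H_{\BB R}$ a subgroup whose
complexification has an open orbit on the flag variety. We express the
Euler--Poincar\'e characteristic of the $H_{\BB R}$-homology of every
Casselman--Wallach representation as an integral, over elliptic classes in
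$H_{\BB R}$, of the regular nilpotent germs of its character.
Whittaker-induced pairs are included.

This proves over $\BB R$ the Euler--Poincar\'e form of the multiplicity formula
conjectured by Prasad and Wan, with a necessary change in the weights attached to
the nilpotent orbits. We give an algorithm for these weights and show that they
can be negative. The proof localizes both sides of the formula on the flag
variety and compares them in a scaling limit.
\end{abstract}

\begin{keyword}
spherical subgroups, multiplicity formula, Euler--Poincar\'e characteristic,
fixed point character formula, constructible functions, nilpotent orbits
\end{keyword}

\end{frontmatter}

\section{Introduction}

Branching multiplicities for a compact Lie group are integrals of characters.
If $\pi$ is a representation of a compact group $G_{\BB R}$ with character
$\theta_\pi$, and $\omega$ is a representation of a closed subgroup $H_{\BB R}$,
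then
$$
\dim \Hom_{H_{\BB R}}(\pi,\omega)
= \int_{H_{\BB R}} \theta_\pi(t) \tr\omega(t^{-1})\, dt .
$$

A representation of a noncompact reductive group still has a character, but this
identity is lost, even for compact $H_{\BB R}$. Take a spherical principal series
of $SL(2,\BB R)$ and $H_{\BB R}=SO(2)$. The trivial representation occurs once,
while $\theta_\pi$ is zero at every regular element of $SO(2)$. The whole
multiplicity comes from the singular elements $\pm1$. It is recorded in the way
$\theta_\pi$ blows up near them in directions transverse to $H_{\BB R}$.

Waldspurger \cite{Wa} found how to count such contributions for the $p$-adic
orthogonal Gan--Gross--Prasad pairs. Wan \cite{W1} then conjectured a formula,
over any local field of characteristic zero, for all reductive spherical pairs
and their Whittaker inductions. It is expected to compute $\dim\Hom$ only under
temperedness hypotheses. For arbitrary representations, Prasad \cite{P} and Wan
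replace $\dim\Hom$ by the Euler--Poincar\'e characteristic $\EP(\pi,\omega)$ of
the Ext groups; they formulate this version for $p$-adic fields.

We prove the Euler--Poincar\'e version over $\BB R$. For every spherical subgroup,
reductive or not, and every Casselman--Wallach representation $\pi$,
\begin{equation} \label{formula}
\EP(\pi,\omega) = \pv\int_\Gamma D^H(t) \tr\omega(t^{-1})
\sum_{\Or} w_t(\Or)\, c_{\pi,\Or}(t)\, dt .
\end{equation}
Here $\Gamma$ is an explicit set of elliptic classes in $H_{\BB R}$. The sum runs
over the regular nilpotent orbits of the centralizer of $t$, and
$c_{\pi,\Or}(t)$ is the coefficient of $\Or$ in the germ of $\theta_\pi$ at $t$.
The weights $w_t(\Or)$ are computed from the centralizers of $t$ and do not
depend on $\pi$. Theorem \ref{main} treats finite-dimensional $\omega$ trivial on
the unipotent radical, and Theorem \ref{whittaker} adds the Whittaker twists.

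In \cite{W1} a positive total weight is divided evenly among some of the orbits
$\Or$. This part of the conjecture has to be changed: for
$SL(2,\BB R)\subset SL(2,\BB R)^3$ two of the eight weights are negative
(Example \ref{trilinear}). In the untwisted case we show that the total weight
is a count of orbits on the real flag manifold (Proposition \ref{total}).

The method comes from Libine's derivation \cite{L} of Harish-Chandra's formula
for the Fourier transform of a coadjoint orbit, which builds on work of Rossmann
and of Schmid and Vilonen \cite{SV}. There an orbit with too few fixed points is
moved to the cotangent bundle of the flag variety $\X$ and scaled until it becomes
the characteristic cycle of a sheaf. The integral is then a sum over fixed points
in $\X$, with Euler characteristics as coefficients. We treat $\EP(\pi,\omega)$ in
the same way. We write it as an Euler integral on $\X$ of distributions on compact
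stabilizers. Scaling these distributions towards a singular element $t$ leaves an
Euler integral over the fixed points of $t$. We then show that this integral sees
only the combination of fixed point coefficients that appears in the leading term
of $\theta_\pi$ at $t$.

To our knowledge, such a formula for all representations of a real group was
previously available in the group case \cite{HMS}, \cite{Re}, for maximal compact
subgroups \cite{W2}, and for the Whittaker model \cite{M}. For tempered
representations of Gan--Gross--Prasad pairs, Beuzart-Plessis \cite{BP} and Luo
\cite{Lu} computed $\dim\Hom$ by local trace formulas; see \cite{CLR} for a recent
application. Our argument needs no trace formula and no classification of
spherical pairs. Finiteness of the homology is studied in \cite{AGKL}. W.-W.~Li
\cite{Li} used regular holonomic modules to study the Euler--Poincar\'e
characteristic for Harish-Chandra modules.

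We do not prove the vanishing of higher Ext groups that would turn
(\ref{formula}) into a formula for $\dim\Hom$ in the tempered cases, and we say
nothing about $p$-adic fields.

\section{The Euler--Poincar\'e Characteristic of a Spherical Pair}
\label{setup}

Throughout, $G$ is a connected complex reductive group and $H$ is a connected
algebraic subgroup, both defined over $\BB R$. We assume that $H$ is
{\em spherical}: it has an open orbit on the flag variety $\X$ of $G$. It then has
finitely many orbits (see \cite{Kn}). Let $G_{\BB R}\subset G(\BB R)$ and
$H_{\BB R}\subset H(\BB R)\cap G_{\BB R}$ be open subgroups, and let $L$ be a
maximal compact subgroup of $H_{\BB R}$.

The Borel subalgebra at $x\in\X$ is $\g b_x$, and $H_x$, $L_x$ denote stabilizers.
A compact group fixing $x$ lies in a maximal torus of $G$ fixing $x$, so it is
abelian. Lie algebras of compact groups are real, but are complexified in
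expressions such as $\g h/\g l$.

A {\em representation} of $G_{\BB R}$ is a smooth admissible Fr\'echet
representation of moderate growth and finite length. For a finite-dimensional
representation $\omega$ of $H_{\BB R}$ put
$$
\EP(\pi,\omega)=\sum_i (-1)^i \dim H_i(\g h,L;\pi\otimes\omega^*).
$$
These are the Schwartz homology groups of $H_{\BB R}$ \cite{CS}. They will be
finite-dimensional in all our cases, and $H_0$ is then dual to
$\Hom_{H_{\BB R}}(\pi,\omega)$.

\separate

We now define the right side of (\ref{formula}), apart from the weights. For $t$
in a compact subgroup of $H$, let $G_t$ and $H_t$ be the identity components of
its centralizers, and let $\X_t$ be the flag variety of $G_t$. The map
$x\mapsto x_t=\g b_x\cap\g g_t$ identifies each component of the fixed point set
$\X^t$ with $\X_t$. If $Q$ is an $H$-orbit, comparison of tangent spaces shows
that $H_t$ is transitive on each component of $Q^t$. So $H_t$ is spherical in
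$G_t$. The same applies to centralizers of compact tori.

For $t\in L$ let $L_t$ be the identity component of the centralizer $Z_L(t)$. Let
$\g z_t$ be the intersection of $\g l$ with the center of $\g g_t$, and let
$Z_t=\exp\g z_t$, a compact torus. Put
$$
\delta(t)=\dim H_t-\dim\X_t-\dim\g z_t, \qquad
D^H(t)=\det(1-t\,|\,\g h/\g h_t).
$$
Since $Z_t$ acts trivially on $\X_t$, we have $\delta(t)\ge0$. Let $\Gamma$ be the
set of conjugacy classes in $L$ with $\delta(t)=0$. Thus $t\in\Gamma$ if the pair
$(G_t,H_t)$ is minimal in the sense of \cite{W1} and has compact common center.

An element near $t$ is conjugate to $te^Y$ with $Y\in\g l_t$ small, and
$\g z_{te^Y}\supset\g z_t+\BB RY$. Hence
$L^{(k)}=\{t:\dim\g z_t=k\}$ is a submanifold, which near $t$ consists of the
conjugates of $t\exp\g z_t$, and $\bigcup_{j\le k}L^{(j)}$ is closed. Near the
class of $t$, the measure $dt$ on $\Gamma\cap L^{(k)}$ is the image of the
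probability Haar measure on $tZ_t$, divided by $|\pi_0Z_L(t)|$.

The integral need not converge absolutely. Fix an invariant inner product on
$\g l$ and an even function $\kappa\in C_c^\infty(\BB R)$ equal to $1$ near $0$.
Put $\kappa_{k,\epsilon}(t)=\kappa(\operatorname{dist}(t,L^{(k)})/\epsilon)$, let
$r$ be the rank of $L$, and define
\begin{equation} \label{pv}
\pv\int_\Gamma f\,dt=
\lim_{\epsilon_0\to0}\cdots\lim_{\epsilon_{r-1}\to0}\ \sum_{k=0}^r
\int_{\Gamma\cap L^{(k)}} f\prod_{j<k}(1-\kappa_{j,\epsilon_j})\,dt .
\end{equation}
For integrable $f$ this is the ordinary integral.

Let $\Or$ run over the connected components of the set of regular nilpotent
elements in $i\g g_{t,\BB R}^*$. There are none unless $G_t$ is quasi-split. Let
$\widehat\Or$ be the Fourier transform of the Liouville measure, normalized as in
\cite{L}. These functions are linearly independent. By \cite{BV} and
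Harish-Chandra's descent (see \cite{BP}, Chapter 4), there are numbers
$c_{\pi,\Or}(t)$ such that, for regular semisimple $Y\in\g g_{t,\BB R}$,
\begin{equation} \label{germ}
\lim_{s\to0^+}s^{\dim\X_t}\,\theta_\pi(te^{sY})
=\sum_\Or c_{\pi,\Or}(t)\,\widehat\Or(Y).
\end{equation}

\separate

We need two facts about cohomology. Whenever a compact group $M\subset H$ acts on
one of the $\g h$-modules below, the two actions are compatible and distributions
on $M$ act by convolution. The Casimir element of $\g m$ is then invertible on the
kernel of averaging over $M^0$. In particular, taking $M$-invariants commutes with
taking cohomology.

\begin{lem} \label{relative}
Let $V$ be a bounded complex of such modules. If $H^*(\g h;V)$ is
finite-dimensional, or zero, then so is $H^*(\g h,M;V)$. The same holds for
homology.
\end{lem}

\pf
The Casimir element is null-homotopic on $C^\bullet(\g h;V)$, so this complex is
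quasi-isomorphic to its $M^0$-invariants. This gives the Hochschild--Serre spectral
sequence $H^p(\g h,M^0;V)\otimes H^q(\g m)\Rightarrow H^{p+q}(\g h;V)$. Argue by
induction on $p$, and take invariants of $\pi_0M$. Homology is treated in the
same way.
\qed

Call a finite-dimensional $\g h$-module $E$ {\em tame} if it is semisimple and the
Lie algebra of the unipotent radical acts by zero. An irreducible
finite-dimensional module $\sigma$ over a parabolic subalgebra $\g p$ defines,
locally on $G/P$, a holomorphic bundle with a $\g g$-action. The complex
$C^\bullet(\g h;\Or_{G/P}(\sigma)\otimes E)$ is the solution complex of a Koszul
complex of twisted $\mathcal D$-modules. For tame $E$, the cohomology modules of
the latter are coherent, and equivariant for a finite cover of $H$ up to a twist
by complex powers of characters. As there are finitely many orbits, they are
regular holonomic. This is \cite{HTT}, Theorem 11.6.1, whose proof applies because
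complex powers of characters define regular connections. We use three
consequences.
\begin{itemize}
\item[(R1)] The cohomology sheaves of the solution complex are locally constant
of finite rank on each $H$-orbit \cite{HTT}.
\item[(R2)] Their stalks do not change if convergent power series are replaced
by formal ones \cite{KK}.
\item[(R3)] If $P$ is real, the distribution and hyperfunction solution
complexes on $(G/P)(\BB R)$ are quasi-isomorphic and constructible \cite{K1}.
\end{itemize}

Let $\pi^{an}\subset\pi$ be the minimal globalization of the underlying
Harish-Chandra module. The functor $\pi\mapsto\pi^{an}$ is exact, and for a
principal series it gives the real analytic sections \cite{KS}.

\begin{lem} \label{comparison}
For tame $E$, the map
$H^*(\g h;\pi^{an}\otimes E)\to H^*(\g h;\pi\otimes E)$ is an isomorphism of
finite-dimensional spaces. If $L$ acts on $E$, the same is true relative to $L$.
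\end{lem}

\pf
Let $I$ be induced from an irreducible finite-dimensional representation of a
minimal parabolic subgroup. By (R3), the duals of the complexes for $I^{an}$ and
$I$ are quasi-isomorphic and have finite-dimensional cohomology. Their
differentials therefore have closed range, and the assertion for $I$ follows by
duality. It extends to any finite-dimensional inducing representation. By
Casselman's theorem every $\pi$ embeds into such an $I$. The long exact sequences
of $0\to\pi\to I\to I/\pi\to0$ now give, by induction on the degree for all $\pi$
at once, both the finiteness and the acyclicity of the cone of the map. Finally,
apply Lemma \ref{relative}.
\qed

\section{Localization on the Flag Variety}

Let $S\subset\X$ be a $G_{\BB R}$-orbit. A character $\nu_x$ of the pair
$(\g b_x,G_{\BB R,x})$ at one point of $S$ determines such a character at every
point. It also determines the germ along $S$ of an equivariant holomorphic line
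bundle with these fibers. Let $\V$ be its sheaf of sections along $S$, extended by
zero. We call $\V$ a {\em standard sheaf}, and quote two results about it.

First, each $H^q(\X,\V)$ is the minimal globalization of a Harish-Chandra module,
and the virtual representations $\pi(\V)=\sum(-1)^qH^q(\X,\V)$ generate the
Grothendieck group \cite{HT}, \cite{KS}, \cite{K2}.

Second, the character of $\pi(\V)$ is given by the fixed point formula conjectured
by Kashiwara and proved in \cite{SV}, Section 5. Let $g\in G_{\BB R}$ be regular
semisimple and $x\in\X^g$. Let $\bar{\g n}$ be the nilradical of the $g$-stable
Borel subalgebra opposite to $\g b_x$. On the open cell $\exp(\bar{\g n})x$, the
sections of $\V$ killed by $\bar{\g n}$ form a constructible sheaf $\mathcal F$.
Let $C(x)$ be the linear subspace of this cell on which the eigenvalues of $g$
have modulus less than $1$. Then
\begin{equation} \label{character}
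\theta_{\pi(\V)}(g)=\sum_{x\in\X^g}
\frac{\sum_i(-1)^i\tr\bigl(g\,|\,H^i_c(C(x),\mathcal F)\bigr)}
{\det(1-g\,|\,T_x^*\X)} .
\end{equation}
The numerators are the local Lefschetz numbers of Goresky and MacPherson
\cite{GM}. We have passed by duality from the maximal globalizations used in
\cite{SV} to the minimal ones.

\separate

Integrals against $d\chi$ are taken with respect to the compactly supported Euler
characteristic of semialgebraic sets. If a compact group $R$ acts on such a set
$\mathcal Y$, counting the $R^0$-orbits in an $R$-orbit gives, for invariant $f$,
\begin{equation} \label{orbifold}
\int_{R\backslash\mathcal Y}\frac{f(y)}{|\pi_0R_y|}\,d\chi=
\frac1{|\pi_0R|}\int_{R^0\backslash\mathcal Y}
\frac{f(y)}{|\pi_0(R^0)_y|}\,d\chi .
\end{equation}

Let $M\subset H_x$ be compact, $\nu$ a character of $(\g b_x,M)$, and $E$ a tame
$(\g h,M)$-module. The Verma module
$V(x,\nu)=\mathcal U(\g g)\otimes_{\g b_x}\nu^{-1}$ has as its dual the formal
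sections at $x$ of the line bundle with fiber $\nu$. By (R1), (R2) and Lemma
\ref{relative}, we may define the {\em local term}
$$
e(x,M,\nu)=\sum_i(-1)^i\dim H_i\bigl(\g h,M;V(x,\nu)\otimes E^*\bigr).
$$

\begin{prop} \label{localization}
For a tame $(\g h,L)$-module $E$,
$$
\sum_{p,q}(-1)^{p+q}\dim H^p\bigl(\g h,L;H^q(\X,\V)\otimes E\bigr)
=\int_{L\backslash S}e(x,L_x,\nu_x)\,d\chi .
$$
\end{prop}

\pf
Let $\mathcal A^\bullet$ be the Dolbeault resolution of $\V\otimes E$ by smooth
forms, with $\g h_{\BB R}$ acting by Lie derivatives. Let
$\rho:\X\to L\backslash\X$ be the projection and put
$$
\mathcal B(U)=C^\bullet\bigl(\g h,L;\Gamma(\rho^{-1}U,\mathcal A^\bullet)\bigr).
$$
This is a complex of soft sheaves on $L\backslash\X$, with zero stalks outside
$L\backslash S$. The left side is the Euler characteristic of its global sections.
We must show that $\mathcal B$ is constructible and compute its stalks.

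Triangulate $L\backslash\X$ compatibly with the $L$-orbit types and with the images
of $S$ and of the $H$-orbits. Let $U$ be a ball in an open simplex in
$L\backslash S$, and let $u\in U$. The set $\rho^{-1}U$ lies in one $H$-orbit and
deformation retracts onto $\rho^{-1}u$. By (R1), restriction from $\rho^{-1}U$ to
$\rho^{-1}u$ is an isomorphism on the hypercohomology of
$C^\bullet(\g h;\mathcal A^\bullet)$. Lemma \ref{relative}, applied to the cone,
shows that $\mathcal B(U)\to\mathcal B_u$ is a quasi-isomorphism. So the cohomology
of $\mathcal B$ is locally constant on each open simplex.

Let $u=\rho(x)$ and $M=L_x$, and let $\Sigma$ be an $M$-stable slice to $Lx$ at
$x$. The complex $C^\bullet(\g h;\mathcal A^\bullet)$ is the de~Rham complex, with
coefficients, of the Lie algebroid $\g A=\g h\ltimes T^{0,1}\X$, and $\mathcal B$
consists of its $L$-basic forms. Let $\g A_\Sigma$ be the preimage of
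$T_{\BB C}\Sigma$ under the anchor map. Since
$\g A|_\Sigma=\g m^\perp_{\BB C}\oplus\g A_\Sigma$, where
$\g m^\perp\subset\g l$, restriction to $\Sigma$ identifies $\mathcal B_u$ with the
$M$-basic germs of forms on $\g A_\Sigma$. The action of $L$ on $\g A$ is generated
by sections of $\g A$. Hence the chart $(Y,y)\mapsto e^Yy$ identifies $\g A$ near
$x$ with $T_{\BB C}\g m^\perp\times\g A_\Sigma$, compatibly with $M$. The
Poincar\'e lemma along $\g m^\perp$ gives
$$
\mathcal B_u\simeq C^\bullet(\g h,M;\mathcal A^\bullet_x)
\simeq C^\bullet(\g h,M;\V_x\otimes E).
$$
By (R2) and Lemma \ref{relative} we may replace $\V_x$ by its completion. The
result is dual to the complex defining $e(x,M,\nu_x)$.
\qed

\section{General Properties of the Local Terms}

The real structure plays no part in this section. A {\em line} in $\X$ is a fiber
of the projection $p_s$ to the partial flag variety attached to a simple
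reflection $s$. Given $M\subset H_x$ and a line $\ell\ni x$, choose a maximal torus
$T\supset M$ of $G$ fixing $x$. Let $\alpha$ be its weight on $T_x^*\ell$, and let
$x'$ be its other fixed point on $\ell$. Let $N_x^*$ be the conormal space to $Hx$
at $x$.

Of the following four rules, (A) is a count of Blattner type. Rules (T) and (U)
are versions of the Hecht--Schmid character identities, named after the
corresponding types of orbits in \cite{Kn}.

\begin{lem} \label{rules}
\quad
\begin{itemize}
\item[\rm(V)] If $H_x$ has a compact subgroup of larger dimension than $M$, then
$e(x,M,\nu)=0$.
\item[\rm(A)] If some $Z\in i\g m$ has only positive eigenvalues on $N_x^*$, then
$$
e(x,M,\nu)=\sum_{k\ge0}\int_M\nu(m)\tr(m|E)\tr(m|S^kN_x^*)
\det\bigl(1-m\,|\,(\g h_x/\g m)^*\bigr)\,dm,
$$
where $dm$ is the probability Haar measure.
\item[\rm(T)] If $\alpha$ is nontrivial on $M^0$ and
$y\in\ell\setminus\{x,x'\}$, then
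$$
e(x,M,\nu)+e(x',M,\nu\alpha^{-1})=e(y,M_y,\nu_y),
$$
where $\nu_y$ is the conjugate of $\nu$ under the root $SL(2)$ of $\alpha$. It
agrees with $\nu$ on $M_y=M\cap\ker\alpha$.
\item[\rm(U)] If a nilpotent element $u\in\g h_x$ acts nontrivially on $\ell$, then
$$
e(x,M,\nu)+e(x',M,\nu\alpha^{-1})=0 .
$$
\end{itemize}
\end{lem}

\pf
(V) The group $M$ lies in a compact abelian subgroup of $H_x$ of larger dimension.
Take $Z\notin\g m$ in its Lie algebra. It acts semisimply on
$V(x,\nu)\otimes E^*$. Let $H_i$ be the homology relative to $M$, and $H'_i$ the
homology relative to $M$ and $Z$. The Gysin sequence
$H_i\to H'_i\to H'_{i-2}\to H_{i-1}$ shows that the $H_i'$ are finite-dimensional
and that $\sum(-1)^i\dim H_i=0$.

(A) By the Poincar\'e--Birkhoff--Witt theorem, $V(x,\nu)$ has an increasing
filtration by $(\g h,M)$-modules with quotients
$\mathcal U(\g h)\otimes_{\g h_x}(S^kN_x\otimes\nu^{-1})$. By Shapiro's lemma, the
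$k$-th quotient contributes the homology of the finite-dimensional complex
$(\Lambda^\bullet(\g h_x/\g m)\otimes S^kN_x\otimes\nu^{-1}\otimes E^*)^M$.
The hypothesis makes this complex zero for large $k$. Sum the Euler
characteristics and replace $m$ by $m^{-1}$.

For the last two rules let $\g p$ be the parabolic subalgebra of $\ell$. Then
$V(x,\nu)$ and $V(x',\nu\alpha^{-1})$ are induced from Verma modules $U$ and $U'$
of its Levi quotient. Their weights are $\nu^{-1}\alpha^k$, with $k\le0$ and $k>0$
respectively, and they have the same infinitesimal character. Let $\mathcal L$ be
any $M$-equivariant module over the Levi quotient with this infinitesimal
character, in which each weight $\nu^{-1}\alpha^k$, $k\in\BB Z$, occurs once and no
other weight occurs. By the theory of $\g{sl}(2)$ it has the same composition
factors as $U\oplus U'$. Each of these is a Verma module or a quotient of two, so
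all the homology groups involved are finite-dimensional. Therefore the left side
of (T) and (U) is the Euler characteristic of
$H_*(\g h,M;\operatorname{ind}_{\g p}^{\g g}\mathcal L\otimes E^*)$.

(U) The element $u$ acts on $U'$ as a nonzero root vector $u_\alpha$. Take for
$\mathcal L$ the localization $U'[u_\alpha^{-1}]$. Then $u$ is bijective on
$\mathcal L$ and nilpotent on $\g g$ and $E$. By the filtration by degree, its Lie
derivative is bijective on
$C_\bullet(\g h;\operatorname{ind}\mathcal L\otimes E^*)$. It is also
null-homotopic, so the complex is acyclic. Apply Lemma \ref{relative}.

(T) Let $U_y$ be the Verma module of the Levi quotient that induces $V(y,\nu_y)$.
Let $\Pi$ be the Bernstein functor from $M_y$ to $M$ (\cite{KV}, Chapter II). If
$Z\in\g m\setminus\g m_y$, then $U_y$ is free of rank one over $\BB C[Z]$. So the
higher derived functors of $\Pi$ vanish on $U_y$, and $\Pi U_y$ contains once each
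character of $M$ that extends $\nu^{-1}|_{M_y}$. Thus we can take
$\mathcal L=\Pi U_y$. The functor $\Pi$ and its derived functors commute with
induction from $\g p$, with restriction to $\g h$, and with tensoring by $E^*$.
Shapiro's lemma gives
$$
H_*(\g h,M;\operatorname{ind}\Pi U_y\otimes E^*)
=H_*(\g h,M_y;V(y,\nu_y)\otimes E^*). \qed
$$

For $t\in M$, small $Y\in\g m$, and a finite-dimensional $M$-module $B$, put
$$
J_t(Y,B)=\det(1-te^Y\,|\,B/B^t)\cdot\det\Bigl(\frac{e^Y-1}{Y}\,\Big|\,B^t\Bigr),
\qquad
j_{t,x}(Y)=\frac{J_t(Y,\g h^*)}{J_t(Y,T_x^*\X)} .
$$
These functions are analytic and nonzero near $0$. A distribution $\beta$ on a
vector space has {\em degree} $d$ if
$\langle\beta,f(\cdot/\epsilon)\rangle=\epsilon^d\langle\beta,f\rangle$ for
$\epsilon>0$. Thus the delta function has degree $0$.

\begin{prop} \label{descent}
\quad
\begin{enumerate}
\item There is a unique distribution $\mu_{x,M}$ on $M$ such that
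$e(x,M,\nu)=\langle\mu_{x,M},\nu\cdot\tr(\cdot|E)\rangle$ for all $\nu$ and $E$.
These distributions are compatible with conjugation by $H$.
\item For a compact torus $A\subset H_x$ we have
$\mu_{x,A}(e^Y)=j_{1,x}(Y)\beta_{x,A}(Y)$ near $0$. Here $\beta_{x,A}$ is a
distribution on $\g a$ of degree $\dim H-\dim\X$, invariant under translation by
the elements of $\g a$ that are central in $\g g$.
\item Let $t\in M$ and $A=M^0$. Write $\beta^t$ for the distributions in (2)
attached to the pair $(G_t,H_t)$. Then near $Y=0$,
\begin{equation} \label{desc}
\mu_{x,M}(te^Y)=\frac{j_{t,x}(Y)}{|\pi_0M|}\,\beta^t_{x_t,A}(Y).
\end{equation}
\end{enumerate}
\end{prop}

\pf
We first show that (T) and (U) reduce every pair $(x,M)$, in finitely many steps
independent of $\nu$ and $E$, to pairs covered by (V) or (A). We use induction on
$\dim M$ and stop whenever (V) applies. Fix $Z\in i\g m$ with the same centralizer
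$G'$ as $M^0$, and let $H'=(H\cap G')^0$.

If some root of $\g b_x$ is negative on $Z$, then some simple root is. Rule (T) for
this root replaces $(x,M)$ by $(y,M_y)$, which has a smaller group, and by
$(x',M)$, which has one such root fewer. So assume that $Z$ has nonnegative
eigenvalues on $T_x^*\X$. The simple roots of $G'$ at $x$ are then simple for $G$.

If $H'x$ is open in $G'x$, then $Z$ has no zero eigenvalue on $N_x^*$, and (A)
applies. Otherwise some line $\ell\subset G'x$ through $x$ is not contained in
$\overline{H'x}$. The connected stabilizer of $\ell$ in $H'$ has an open orbit on
$\ell$. This orbit misses $x$, so the stabilizer fixes $x$. As (V) does not apply,
the stabilizer is the product of $M^0_{\BB C}$ and a unipotent group. So (U)
applies, and replaces $x$ by a point $x'\in G'x$ whose $H'$-orbit has dimension
one greater. This completes the reduction.

The series in (A) defines a distribution, so (1) follows. Uniqueness and
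compatibility with conjugation are seen by taking $E=\BB C$. Summing over the
twists of $\nu$ by characters of $\pi_0M$ also gives
$\mu_{x,M^0}=|\pi_0M|\,\mu_{x,M}|_{M^0}$.

For (2), define the germ $\beta_{x,A}$ by the stated identity. We have
$j_{1,x'}=\alpha\, j_{1,x}$, and $j_{1,y}=j_{1,x}$ on $\g a_y$. So the rules (T)
and (U) become, respectively,
\begin{equation} \label{infinitesimal}
\beta_{x,A}+\beta_{x',A}=\frac{\beta_{y,A_y^0}}{|\pi_0A_y|}
\qquad\text{and}\qquad
\beta_{x,A}+\beta_{x',A}=0 .
\end{equation}
In case (V) the germ is zero. In case (A) we use the equality
$(\g h_x/\g a)^*-N_x^*=\g h^*-\g a^*-T_x^*\X$ of virtual modules. It shows that
$\beta_{x,A}$ is the boundary value, from the direction $-Z$, of
$$
\det\bigl(-Y\,|\,(\g h_x/\g a)^*\bigr)\det(-Y\,|\,N_x^*)^{-1}\,dY .
$$
This has the required degree and invariance, and (\ref{infinitesimal}) preserves
both.

For (3) it suffices to check that the right side of (\ref{desc}) obeys the four
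rules near $t$. In case (V) the larger compact group can be chosen to contain $M$.
It centralizes $t$, so (V) applies in $G_t$. In case (A) the conormal space for
$G_t$ is $(N_x^*)^t$, so (A) applies in $G_t$, and (\ref{desc}) follows by
separating the factors on which $t$ acts nontrivially.

In cases (T) and (U), suppose first that $\alpha(t)\ne1$. Then $x_t=x_t'$ and
$j_{t,x'}=-\alpha\, j_{t,x}$, so the two terms on the left cancel. The right side
of (T) vanishes near $t$, because $t\notin M_y$. If $\alpha(t)=1$, then $\ell$ is a
line in $\X_t$ and $j_{t,x'}=\alpha\, j_{t,x}$. The rule is now
(\ref{infinitesimal}) for $G_t$. Indeed, in case (T) we have
$|\pi_0M_y|=|\pi_0M|\,|\pi_0A_y|$, and in case (U) we may replace $u$ by its
$t$-invariant component.
\qed

\section{The Weights of the Regular Nilpotent Orbits}

Fix $t\in L$. Let $\mathcal C_t$ be the finite-dimensional space of functions on
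$\X_t$ invariant under $G_t(\BB R)^0$. Let $Y\in\g g_{t,\BB R}$ be regular
semisimple, with hyperbolic part $Y_h$. For a zero $x$ of $Y_h$, let $C_Y(x)$ be
the set of points that tend to $x$ under $e^{sY_h}$ as $s\to+\infty$. For
$\phi\in\mathcal C_t$ put
$$
d_{Y,x}(\phi)=\int_{C_Y(x)}\phi\,d\chi, \qquad
F_\phi(Y)=\sum_{x\in\X_t^Y}\frac{d_{Y,x}(\phi)}{\det(Y\,|\,T_x\X_t)} .
$$
Up to sign conventions, $F_\phi$ is the fixed point sum of \cite{L}, Section 3, at
$\lambda=0$.

To a standard sheaf $\V$ we attach the function $\phi_t\in\mathcal C_t$ given by
$$
\phi_t(y)=\sum_{x\in S^t,\ x_t=y}
\frac{\nu_x(t)}{\det\bigl(1-t\,|\,T_x^*\X/(T_x^*\X)^t\bigr)} .
$$

\begin{lem} \label{leading}
We have $F_{\phi_t}=\sum_\Or c_{\pi(\V),\Or}(t)\,\widehat\Or$.
\end{lem}

\pf
Apply (\ref{character}) to $g=te^{sY}$ for small $s>0$. The fixed points and the
cells $C(x)$ do not depend on $s$. As $s\to0$, the numerator at $x$ tends to the
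Lefschetz number of $t$ on $H_c^*(C(x),\mathcal F)$. Since $t$ lies in a compact
group acting on $(C(x),\mathcal F)$, this number is the Euler integral over
$C(x)^t=C_Y(x)$ of the trace of $t$ on the stalks. That trace is $\nu_y(t)$ at
$y\in S$ and zero elsewhere. The denominator is asymptotic to
$$
s^{\dim\X_t}\det(Y\,|\,T_x\X_t)\det\bigl(1-t\,|\,T_x^*\X/(T_x^*\X)^t\bigr),
$$
and the last factor is constant on each component of $\X^t$. Compare with
(\ref{germ}).
\qed

Write $Y\in\g l_t$ as $Y_0+Y_1$, with $Y_0\in\g z_t$ and $Y_1\perp\g z_t$. Let
$dY_0$ correspond to the probability Haar measure on $Z_t$. If a torus $A$ with
$Z_t\subset A\subset L_t$ fixes $x\in\X_t$, Proposition \ref{descent} gives
\begin{equation} \label{split}
\beta^t_{x,A}=dY_0\otimes\bar\beta_{x,A}(Y_1),
\qquad \text{with $\bar\beta_{x,A}$ of degree $\delta(t)$.}
\end{equation}

Now assume that $\delta(t)=0$, and put
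$$
a(x,A)=\langle\bar\beta_{x,A},\kappa(|Y_1|)\rangle .
$$
Differentiating the homogeneity relation shows that $\bar\beta_{x,A}$ kills
$|Y_1|\kappa'(|Y_1|)$ for every admissible $\kappa$. Hence it kills all radial test
functions that vanish near $0$, and $a(x,A)$ does not depend on $\kappa$. Let
$a(x)=a(x,(L_t)_x^0)$. This function is constructible, because it is locally
constant on the points of one $H_t$-orbit with a given stabilizer in $L_t$. Define
$$
I_t(\phi)=\int_{L_t\backslash\X_t}\frac{a(x)\,\phi(x)}{|\pi_0(L_t)_x|}\,d\chi .
$$

\begin{lem} \label{pullback}
If $\phi\in\mathcal C_t$ is constant along the fibers of some $p_s$, then
$I_t(\phi)=0$.
\end{lem}

\pf
Let $\ell$ be a line in $\X_t$ and $R$ the identity component of its stabilizer in
$L_t$. By (\ref{orbifold}) it suffices to prove that
$\int_{R\backslash\ell}a(x)|\pi_0R_x|^{-1}d\chi=0$. There are three cases.

Suppose that $R$ acts on $\ell$ through a circle. Then $R$ is a torus $A$, and the
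quotient is a closed interval. The integral is
$a(x,A)+a(x',A)-a(y,A_y^0)/|\pi_0A_y|$, which is zero by (\ref{infinitesimal}).

Suppose that $R$ is transitive on $\ell$, and let $A=R_x^0$. By (V) we have
$\beta^t_{y,A_y^0}=0$, so $a(x,A)=-a(x',A)$. An element of $R$ normalizing $A$
takes $x$ to $x'$, so also $a(x,A)=a(x',A)$. Thus $a(x)=0$.

Finally, suppose that $R=A$ acts trivially on $\ell$. The function $a(x,A)$ is
invariant under the connected group $R'$ of elements of $H_t$ that centralize $A$
and preserve $\ell$. This group has an open orbit on $\ell$. If a torus in $R'$
acts nontrivially, the integral is the sum of the values at its two fixed points,
and these vanish by (V). Otherwise $R'$ has one fixed point $x$ and acts by
translations on the complement. The integral is then $a(x,A)+a(x',A)$, which is
zero by (\ref{infinitesimal}).
\qed

\begin{prop} \label{factor}
If $\phi\in\mathcal C_t$ and $F_\phi=0$, then $I_t(\phi)=0$.
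\end{prop}

\pf
The operators $1-p_s^*p_{s*}$ generate an action of the Weyl group $W$ of $G_t$ on
$\mathcal C_t$. This is the usual action of the Hecke algebra at $q=1$, twisted by
the sign. So $\phi=\phi_0+\sum_sp_s^*\psi_s$, where $\phi_0$ is $W$-invariant; that
is, $p_{s*}\phi_0=0$ for all $s$. By Lemma \ref{pullback} it is enough to show that
$\phi_0=0$.

Let $x,x'$ be the zeroes of $Y$ on a $Y$-stable line $\ell$. Define $d_{Y,\ell}$ on
the partial flag variety in the same way as $d_{Y,x}$. We claim that
\begin{equation} \label{dline}
d_{Y,x}(p_s^*\psi)=d_{Y,\ell}(\psi), \qquad
d_{Y,x}(\phi)+d_{Y,x'}(\phi)=d_{Y,\ell}(p_{s*}\phi).
\end{equation}
The first identity holds because $C_Y(x)\to C_Y(\ell)$ is an affine bundle. If
$Y_h$ acts nontrivially on $\ell$, the second holds because
$p_s^{-1}C_Y(\ell)=C_Y(x)\sqcup C_Y(x')$. Otherwise its right side equals
$\int_\ell d_{Y,y}(\phi)\,d\chi(y)$. The elliptic part of $Y$ rotates $\ell$ and
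preserves the integrand, so only $x$ and $x'$ contribute.

The denominators of $F$ at $x$ and $x'$ are opposite. By (\ref{dline}) we get
$F_{p_s^*\psi}=0$, and all the terms of $F_{\phi_0}(Y)$ are equal. Hence
$d_{Y,x}(\phi_0)=0$ for all $Y$ and all its zeroes $x$.

Given $x\in\X_t$, choose a real Cartan subalgebra in $\g b_x$. Choose a regular
element $Y$ of it on which the real roots occurring in $T_x\X_t$ are positive. We
prove $\phi_0(x)=0$ by induction on the number of eigenvalues of $Y$ on $T_x\X_t$
with negative real part. If there are none, then $C_Y(x)=\{x\}$ and
$\phi_0(x)=d_{Y,x}(\phi_0)=0$. Otherwise one of them belongs to a line $\ell$, and
its root is neither real nor imaginary. A real unipotent subgroup is then
transitive on the complement in $\ell$ of one of the points $x,x'$. So
$0=p_{s*}\phi_0(\ell)=\phi_0(x)+\phi_0(x')$. The induction hypothesis applies to
$x'$.
\qed

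Put $q_t=\dim\g h_t/\g l_t$. By Proposition \ref{factor} there are numbers
$w_t(\Or)$, the {\em weights}, such that
\begin{equation} \label{weights}
\sum_\Or w_t(\Or)\,c_\Or=(-1)^{q_t}I_t(\phi)
\qquad\text{whenever}\qquad F_\phi=\sum_\Or c_\Or\,\widehat\Or .
\end{equation}
This is a finite linear system, and any solution can be used below. It involves
only the real groups $G_t$, $H_t$, $L_t$ and the inner product. The reduction in
the proof of Proposition \ref{descent} computes the numbers $a(x)$ that enter it.

\section{The Multiplicity Formula}

\begin{thm} \label{main}
Let $H\subset G$ be spherical, let $\pi$ be a representation of $G_{\BB R}$, and
let $\omega$ be a finite-dimensional representation of $H_{\BB R}$ trivial on the
unipotent radical. Then $H_*(\g h,L;\pi\otimes\omega^*)$ is finite-dimensional, the
principal value below exists, and
$$
\EP(\pi,\omega) = \pv\int_\Gamma D^H(t) \tr\omega(t^{-1})
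\sum_{\Or} w_t(\Or)\, c_{\pi,\Or}(t)\, dt ,
$$
with the weights defined by (\ref{weights}).
\end{thm}

\pf
We may take $\omega$ irreducible. Let $q=\dim\g h/\g l$ and
$E=\omega^*\otimes\Lambda^q(\g h/\g l)$, where $\g h$ acts on the second factor by
$\tr ad$. This module is tame, and Poincar\'e duality identifies
$H_i(\g h,L;\pi\otimes\omega^*)$ with $H^{q-i}(\g h,L;\pi\otimes E)$. Lemma
\ref{comparison} gives the finiteness and lets us replace $\pi$ by $\pi^{an}$. Both
sides are additive, so we may assume that $\pi=\pi(\V)$.

For a smooth class function $f$ on $L$ put
$$
\Theta(f)=\int_{L\backslash S}\langle\mu_{x,L_x},\nu_xf\rangle\,d\chi .
$$
The integrand is constant on the open simplices used in Proposition
\ref{localization}. Indeed, along such a simplex we can choose $x$ continuously with
a fixed stabilizer $M$. These points are conjugate under the centralizer of $M$ in
$H$, and $\nu_x|_M$ is constant. Propositions \ref{localization} and \ref{descent}
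give
\begin{equation} \label{EPTheta}
\EP(\pi,\omega)=(-1)^q\,\Theta\bigl(\tr(\cdot|E)\bigr).
\end{equation}

Let $t\in L^{(k)}$, and let $f$ be supported in a small neighborhood of the class
of $t$. Then $\langle\mu_{x,L_x},\nu_xf\rangle$ is a sum of contributions from the
finitely many conjugates $t'$ of $t$ in $L_x$. As $L_x$ is abelian, the pairs
$(x,t')$ that occur are parametrized by $Z_L(t)\backslash S^t$. By (\ref{desc}) and
(\ref{orbifold}),
$$
\Theta(f)=\frac1{|\pi_0Z_L(t)|}\int_{L_t\backslash S^t}
\frac{\bigl\langle\beta^t_{x_t,L_x^0}(Y),\
j_{t,x}(Y)\,\nu_x(te^Y)\,f(te^Y)\bigr\rangle}{|\pi_0(L_t)_x|}\,d\chi .
$$

Replace $f$ by $f\kappa_{k,\epsilon}$. The geodesic $s\mapsto te^{Y_0}e^{sY_1}$ is
normal to $L^{(k)}$, so $\kappa_{k,\epsilon}(te^Y)=\kappa(|Y_1|/\epsilon)$. By
(\ref{split}), for any test function $\Phi$,
$$
\bigl\langle\beta^t,\Phi\,\kappa(|Y_1|/\epsilon)\bigr\rangle
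=\epsilon^{\delta(t)}\int_{\g z_t}
\bigl\langle\bar\beta,\Phi(Y_0+\epsilon Y_1)\,\kappa(|Y_1|)\bigr\rangle\,dY_0 .
$$
As $\epsilon\to0$ this tends to $0$ if $\delta(t)>0$, and to
$a(x_t)\int\Phi(Y_0)\,dY_0$ if $\delta(t)=0$. For $t'=te^{Y_0}$ we have
$G_{t'}=G_t$ and
$$
j_{t,x}(Y_0)=D^H(t')\big/\det\bigl(1-t'\,|\,T_x^*\X/(T_x^*\X)^t\bigr).
$$
So the limit of the Euler integral is
$\int f(t')D^H(t')I_{t'}(\phi_{t'})\,dY_0$ when $\delta(t)=0$. A partition of unity
now gives
\begin{equation} \label{scaling}
\lim_{\epsilon\to0}\Theta(f\kappa_{k,\epsilon})
=\int_{\Gamma\cap L^{(k)}}f(t)\,D^H(t)\,I_t(\phi_t)\,dt
\end{equation}
for every smooth class function $f$ that vanishes near $\bigcup_{j<k}L^{(j)}$.

For such $f$ and small $\epsilon$, the function $f(1-\kappa_{k,\epsilon})$ is smooth
and vanishes near $\bigcup_{j\le k}L^{(j)}$. Write
$\Theta(f)=\Theta(f\kappa_{k,\epsilon})+\Theta(f(1-\kappa_{k,\epsilon}))$ and use
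descending induction on $k$. We find that the limits in (\ref{pv}) exist and
$$
\Theta(f)=\pv\int_\Gamma f(t)\,D^H(t)\,I_t(\phi_t)\,dt
$$
for all $f$. Finally, $t$ acts orthogonally on $\g h_{\BB R}/\g l$, so
$(-1)^q\tr(t|E)=(-1)^{q_t}\tr\omega(t^{-1})$. By Lemma \ref{leading} and
(\ref{weights}), we have
$(-1)^{q_t}I_t(\phi_t)=\sum w_t(\Or)c_{\pi,\Or}(t)$. Substitute these into
(\ref{EPTheta}).
\qed

\separate

We turn to characters that are nontrivial on the unipotent radical. Let
$\xi:H\to\BB G_a$ be a nonzero homomorphism defined over $\BB R$, and let
$\psi=e^{i\xi}$. Assume that there is a cocharacter $\gamma$ of $G$, defined over
$\BB R$, that normalizes $H$, centralizes a Levi factor $H_0\supset L$, and
satisfies
$$
\xi\bigl(\gamma(c)h\gamma(c)^{-1}\bigr)=c^m\xi(h), \qquad m\ne0 .
$$
This holds for Whittaker inductions. There $H=H_0\ltimes U$, where $U$ is the
unipotent radical of a real parabolic subgroup, $\xi$ is a generic character of
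$U$, and $H_0$ is its connected stabilizer in the Levi subgroup, assumed reductive.
One takes $\gamma$ in the center of the connected stabilizer of the line
$\BB C\xi$. The Whittaker, Bessel, Shalika and Ginzburg--Rallis models are of this
form.

Let $G^+=G\times PGL(2)$ and $G^+_{\BB R}=G_{\BB R}\times PGL(2,\BB R)^0$. Let $H^+$
be the image of $H\rtimes\BB G_m$ under
$$
(h,c)\mapsto\Bigl(h\gamma(c),\begin{pmatrix}c^m&\xi(h)\\0&1\end{pmatrix}\Bigr),
$$
and let $H^+_{\BB R}=H_{\BB R}\rtimes\BB R_{>0}$. The open $H$-orbit in $\X$ is
$\gamma$-stable. So the stabilizer in $H^+$ of one of its points contains a torus
acting nontrivially on $\BB P^1$, and $H^+$ is spherical in $G^+$.

Let $D$ be the discrete series of $PGL(2,\BB R)^0$ of weight $\pm2$ in its Kirillov
model. It consists of the functions $yf(y)$ on $\BB R_{>0}$, with $f$ a Schwartz
function on $[0,\infty)$. The sign is chosen so that the translation by $b$ acts by
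$e^{-iby}$. The leading term of $\theta_D$ at $1$ is $\widehat\Or_D$ for one half
$\Or_D$ of the nilpotent cone.

\begin{thm} \label{whittaker}
Theorem \ref{main} holds with $\omega\otimes\psi$ in place of $\omega$, if
$w_t(\Or)$ is replaced by the weight of $\Or\times\Or_D$ for the pair $(G^+,H^+)$.
\end{thm}

\pf
Extend $\omega$ to a representation $\omega_\sigma$ of $H^+_{\BB R}$ by letting
$c>0$ act by $c^\sigma$. Taking Taylor series at $0$ gives an exact sequence of
$H^+_{\BB R}$-modules
$$
0\to\pi\widehat\otimes\mathcal S(\BB R_{>0})\to\pi\widehat\otimes D\to
\pi\widehat\otimes y\BB C[[y]]\to0 .
$$
The last term is an inverse limit, with surjective transition maps, of successive
extensions of the modules $\pi\otimes c^{mj}$, $j\ge1$. By Lemma \ref{comparison},
$H_*(\g h,L;\pi\otimes\omega^*)$ is finite-dimensional, so $d\gamma$ has finitely
many eigenvalues on it. Hence, for $\sigma$ outside a countable set, all the
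modules $\pi\otimes c^{mj}\otimes\omega_\sigma^*$ have zero $(\g h^+,L)$-homology.
The same is then true of the inverse limit.

The module $\mathcal S(\BB R_{>0})$ is Schwartz induced from $\psi^{-1}$. Shapiro's
lemma \cite{CS} therefore gives
$$
H_*(\g h^+,L;\pi\widehat\otimes D\otimes\omega_\sigma^*)
=H_*(\g h,L;\pi\otimes\omega^*\otimes\psi^{-1}).
$$
Apply Theorem \ref{main} to the left side. The group $L$ commutes with $\gamma$ and
maps trivially to $PGL(2)$. So $\Gamma$, $dt$ and $D^H$ are the same for
$(G^+,H^+)$ as for $(G,H)$. The leading term of $\theta_{\pi\widehat\otimes D}$ at
$t$ is $\sum c_{\pi,\Or}(t)\,\widehat\Or\otimes\widehat\Or_D$.
\qed

\section{The Total Weight and the Trilinear Case}

We compute the sum of the weights (\ref{weights}). This corresponds to the
maximally split Cartan subalgebra, for which the limit cycle of \cite{L} is the
conormal bundle of the closed orbit. In the next lemma ``central'' means central
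in $G$.

\begin{lem} \label{real}
Let $x\in\X(\BB R)$, and let $A\subset H_x(\BB R)$ be a compact torus whose
complexification is a maximal torus of $H_x$. Let $\g z$ be the central part of
$\g a$. Then $\beta_{x,A}$ is a locally integrable function. If $A$ is central, it
equals $(-1)^{\operatorname{codim}Hx}dY$. If $A$ is not central, then
$\dim H-\dim\X>\dim\g z$.
\end{lem}

\pf
If $A$ is central, the reduction in Proposition \ref{descent} uses only (U). Each
step changes the sign and lowers the codimension by one. It keeps $A$ maximal,
since the connected stabilizer of $x'$ fixes $x$. On the open orbit the connected
stabilizer is a Borel subgroup of a reductive group, by the local structure theorem
\cite{BLV}. Its maximal torus is central, so it equals $A_{\BB C}$, and (A) gives
$dY$.

Otherwise we use induction on $\dim G$. By (\ref{desc}) at the points $e^Y$ and by
homogeneity, $\beta_{x,A}$ is a locally integrable function on $\g a\setminus\g z$.
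At generic $Y$ the same identity gives its value
$$
\pm\det(Y\,|\,\g h/\g h^A)\big/\det\bigl(Y\,|\,T_x\X/(T_x\X)^A\bigr),
$$
with a sign independent of $Y$. Both modules are real, so both determinants are
positive. On $\g a/\g z$ the distribution has degree
$\dim H-\dim\X-\dim\g z\ge0$. It cannot have degree $0$, since it would then kill
the radial functions vanishing near $0$. So the degree is positive. The function is
then integrable near $0$, and no nonzero distribution supported at $0$ has this
degree.
\qed

\begin{prop} \label{total}
Let $\delta(t)=0$ and let $G_t$ be quasi-split. Put $H'=H_t(\BB R)^0$. Then
$$
\sum_\Or w_t(\Or)=\sum_x\frac1{|\pi_0H'_x|},
$$
where $x$ runs over representatives of those $H'$-orbits in $\X_t(\BB R)$ for which
every torus in the stabilizer $(H_t)_x$ is central in $G_t$.
\end{prop}

\pf
Let $\phi$ be the indicator function of $\X_t(\BB R)$. Then $F_\phi(Y)$ is the sum
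of $|\det(Y|T_x\X_t)|^{-1}$ over the real zeroes of $Y$. This is the Fourier
transform of the Liouville measure of $T^*\X_t(\BB R)$ under the moment map; compare
\cite{L}, Section 5. A real regular nilpotent element lies in exactly one Borel
subalgebra, which is real. So $F_\phi=\sum\widehat\Or$, and the total weight is
$(-1)^{q_t}I_t(\phi)$.

If $(H_t)_x$ contains a noncentral torus, then by Lemma \ref{real} the torus
$(L_t)_x^0$ is not maximal, and $a(x)=0$ by (V). On each remaining orbit
$a(x)=(-1)^n$, where $n$ is the codimension. Choose $x$ in this orbit so that
$H'_x=M\ltimes U$, with $M\subset L_t$, $M^0=Z_t$, and $U$ unipotent. Since
$\delta(t)=0$, we have $\dim U=n$. The space $L_t\backslash H'/U$ is a contractible
manifold of dimension $q_t-n$, and $L_t\backslash H'x$ is its quotient by $\pi_0M$.
So the orbit contributes $(-1)^n(-1)^{q_t-n}/|\pi_0M|$ to $I_t(\phi)$.
\qed

\begin{rem}
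The sum always includes the open orbits. When it includes no others, it gives,
together with the factor $|\pi_0Z_L(t)|^{-1}$ in $dt$, the total weight proposed in
\cite{W1}. If the centralizer of $t$ in $G_{\BB R}$ is transitive on the regular
nilpotent elements, as it is for general linear groups, then all the
$c_{\pi,\Or}(t)$ are equal. In that case only the total weight enters
(\ref{formula}).
\end{rem}

\begin{ex} \label{trilinear} {\em
Let $H_{\BB R}=SL(2,\BB R)$ be embedded diagonally in $SL(2,\BB R)^3$. Let
$L=SO(2)=\{|z|=1\}$ and $t=\pm1$. Then $\X=(\BB P^1)^3$, and $L$ rotates each factor
about $0$ and $\infty$ through $\alpha=z^{\pm2}$.

Away from the eight fixed points we have $L_x=\{\pm1\}$. There $a(x)$ is $1$ if the
three coordinates are distinct and $0$ otherwise, by (A) and (V). Rule (A) also
gives
$$
\mu_{(0,0,0),L}=-\alpha^{-1}\sum_{k\ge0}\alpha^k\,dm, \qquad
\mu_{(0,0,\infty),L}=\sum_{k\ge0}\alpha^k\,dm .
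$$
The even part of the last series is $\frac12dm+\frac14(\delta_1+\delta_{-1})$. So
$a=-\frac14$ and $a=\frac14$ at these two points.

Let $\Delta\ni0$ and $\Delta'\ni\infty$ be the open orbits of $SL(2,\BB R)$. The
indicator function of each has $F=-\widehat\Or_\pm$ for one of the two half-cones,
because the discrete series occurs in $H^1_c$. The triples of distinct points in
$\Delta^3$, taken modulo $L$, have Euler characteristic $1$. For
$\Delta^2\times\Delta'$ the value is $-1$. The corresponding values of $I_t$ are
$\frac12-\frac14$ and $-\frac12+\frac14$. Since $q_t=2$, we get
$$
w_t(\Or_{\epsilon_1}\times\Or_{\epsilon_2}\times\Or_{\epsilon_3})=
\begin{cases}
-1/4 & \text{if $\epsilon_1=\epsilon_2=\epsilon_3$,}\\
\phantom{-}1/4 & \text{otherwise.}
\end{cases}
$$
The sum is $1$, in agreement with Proposition \ref{total}: there are two open orbits
on $\BB P^1(\BB R)^3$, each with stabilizer $\{\pm1\}$.

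Now let $\pi$ be the product of three holomorphic discrete series of weight $2$.
The regular elements of $L$ contribute
$$
\pv\int_L|1-z^2|^2\,\frac{z^6}{(1-z^2)^3}\,dm=\frac12 ,
$$
and Theorem \ref{main} reads $\EP(\pi,\BB C)=\frac12-\frac14-\frac14=0$. With
nonnegative weights at $\pm1$, the right side would be at least $\frac12$. So the
negative weights cannot be avoided.
}\end{ex}

\end{document}
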